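\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newcommand{\pt}[1]{[\![#1]\!]}
\newcommand{\un}{\underline}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\case}[1]{\medskip\noindent\textsc{#1}}

\begin{document}
\title{Solution of the Hurwitz problem\\ in genus at least 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We determine all exceptional candidate branch data over the sphere whose candidate covering surface has genus at least $2$. They form two infinite families and one sporadic case, and none of them has three branching points. Baroni and Petronio had obtained such a classification when one partition has length two, and Song, Wen and Zhang had shown that there are no exceptions in prime degree. We assume nothing on the partitions or on the degree. The main tool is a $p$-adic gluing theorem, valid in every genus, which realizes a datum of degree $p+e$, with $p>e$ prime, starting from a partial realization of degree $e$.
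\end{abstract}

\noindent
Let $f$ be a degree-$d$ branched cover of the sphere $S$ by the closed connected oriented surface $g\cdot T$ of genus $g$. The local degrees of $f$ over its $n$ branching points give non-trivial partitions $\pi_1,\ldots,\pi_n$ of $d$, whose lengths $\ell_j$ satisfy the Riemann-Hurwitz relation
\begin{equation}\label{RH}
(d-\ell_1)+\ldots+(d-\ell_n)=2(d+g-1).
\end{equation}
Any symbol $(g\cdot T,S,d,n;\pi_1,\ldots,\pi_n)$ with non-trivial partitions obeying~\eqref{RH} is a \emph{candidate branch datum}. It is \emph{realizable} if it comes from some $f$, and \emph{exceptional} if not. The \emph{Hurwitz existence problem} asks for the list of the exceptional data. Over an orientable base of positive genus there are none~\cite{EKS}, which is why only the sphere is considered.

\paragraph{Notation}
As in~\cite{BP}, partitions are written between double brackets. Exponents denote repetitions, so $\pt{2^3,5}=\pt{2,2,2,5}$, and $a^*$ stands for as many entries $a$ as are needed. Permutations are composed from right to left.

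\paragraph{Earlier results}
Item (a) of the next statement is due to Thom~\cite{Thom} and to Edmonds, Kulkarni and Stong~\cite{EKS}, and item (b) is also in~\cite{EKS}. Items (c) and (d) are part of the classification by Baroni and Petronio~\cite{BP} of the exceptional data with a length-$2$ partition, whose genus-$0$ case is due to Pakovich~\cite{Pako}.

\begin{thm}\label{known}
\begin{itemize}
\item[(a)] A candidate branch datum containing $\pt d$ is realizable.
\item[(b)] The exceptional data of degree $4$ are the
$((n-3)\cdot T,S,4,n;\pt{2,2},\ldots,\pt{2,2},\pt{1,3})$.
\item[(c)] For $d\ne4$, an exceptional datum containing $\pt{1,d-1}$ has $n=3$, and its other two partitions are $\pt{2^*}$.
\item[(d)] For $d\neq4$ and $g\geqslant1$, the exceptional data with a length-$2$ partition are
\begin{gather*}
(T,S,6,3;\pt{3,3},\pt{3,3},\pt{2,4}),\qquad (T,S,12,3;\pt{2^6},\pt{3^4},\pt{5,7}),\\
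(T,S,16,3;\pt{2^8},\pt{1,3^5},\pt{8,8}),\qquad (2\cdot T,S,8,4;\pt{2^4},\pt{2^4},\pt{2^4},\pt{3,5}),\\
(T,S,2k,3;\pt{2^k},\pt{2^{k-4},3,5},\pt{k,k})\quad\text{with }k\geqslant4.
\end{gather*}
\end{itemize}
\end{thm}

We remove the hypothesis on the length for all $g\geqslant2$. The full list of exceptions is given in Theorem~\ref{main}. In particular, \emph{every candidate branch datum with $n=3$ and $g\geqslant2$ is realizable}, and item (d) shows that this fails for $g=1$. The exceptional data with $n=3$ have been enumerated by computer up to degree $31$, see~\cite{Zheng,Wang}. A related result on products of three very large conjugacy classes, which concerns genus close to $d/2$, is in~\cite{Dona}.

\paragraph{Prime degree and beyond}
Song, Wen and Zhang~\cite{SWZ} recently proved the conjecture of~\cite{EKS} that there are no exceptional data of prime degree $p$. They construct ``tails'' in characteristic $p$ by a lemma of Henrio~\cite{Henrio}, and lift them by a theorem of Wewers~\cite{Wewers}. The idea of attacking the Hurwitz problem in this way is theirs. We show that any cover of degree $e<p$ can be attached to such a configuration at freely chosen points, at a price in genus. The problem then becomes that of finding a cheap cover of degree $d-p$ using some of the entries of the given partitions.

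\paragraph{Concluding remarks}
We do not classify the exceptional data of genus $0$ or $1$. Zieve's conjecture (see~\cite{Liu}) follows from our theorem for $g\geqslant2$, since every exception contains $\pt{2^*}$, but we do not prove it for $g\leqslant1$. Our argument involves no new machine computation. It does quote published facts on primes (Proposition~\ref{primes}), among them the verification of Goldbach's conjecture up to $4\cdot10^{18}$.

Section~\ref{seeds} introduces the partial realizations, that we call seeds. Section~\ref{gluing} proves the gluing theorem, and Section~\ref{models} constructs seeds. The classification is stated in Section~\ref{statement}, and realizability is established in Sections~\ref{three} and~\ref{more}.

\section{Marked covers and seeds}\label{seeds}

Until the end of Section~\ref{models} we fix a candidate branch datum
$\D=(g\cdot T,S,d,3;\pi_1,\pi_2,\pi_3)$
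and the points $q_1=0$, $q_2=1$, $q_3=\infty$ of $S$. The fibres over them are called \emph{special}.

\begin{defn}
A \emph{marked cover} is a branched cover $Y\to S$, with $Y$ possibly disconnected or empty, together with a finite set $M\subset Y$ of \emph{marks} meeting every component. Its \emph{cost} is $|M|-\chi(Y)/2$. It is a \emph{seed} for $\D$ if, for $j=1,2,3$, the local degrees at the unmarked points over $q_j$ form a sub-array of $\pi_j$. The other entries of $\pi_j$ are \emph{unused}.
\end{defn}

Arbitrary branching is allowed outside the special fibres. The cost is additive under disjoint union, and it equals $\gamma+|M|-1$ if $Y$ is connected of genus $\gamma$. We describe a connected marked cover by its three special fibres, with the marks underlined. If there is no mark in these fibres, we put one anywhere.

Recall that a cover of degree $e$ is encoded by a sequence $\theta_1,\theta_2,\ldots$ of permutations of $e$ letters with trivial product. The points of a fibre correspond to the cycles of a $\theta_j$, and the components to the orbits. If $\tau$ is a transposition, replacing $\theta_j$ by the pair $\theta_j\tau,\tau$ creates a simple branching point and has one of two effects. It either \emph{splits} a point into two, with any prescribed local degrees of the same sum, leaving $Y$ unchanged; or it \emph{joins} two prescribed points of the fibre, lowering $\chi(Y)$ by $2$.

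\begin{lemma}[Trade]\label{trade}
Suppose that the local degrees of a non-empty set of marks over $q_j$ have the same sum as some unused entries of $\pi_j$. Then these marks can be replaced by unmarked points having those entries as local degrees, so that the cost drops by $1$. The result is a seed if the component of the new points still has a mark.
\end{lemma}

\begin{proof}
If there are $r$ such marks, perform $r-1$ joins, unmark, and split.
\end{proof}

We call a seed \emph{reduced} if the hypothesis of Lemma~\ref{trade} never holds, all ramification points outside the special fibres are marked, and the marks outside the special fibres have distinct images.

\begin{prop}\label{reduced}
Every seed can be replaced by a reduced one of the same degree and no larger cost.
\end{prop}

\begin{proof}
Factoring the permutations, we can always arrange that each $\theta_i$ with $i>3$ is either an unmarked transposition or a single marked cycle, possibly of length $1$.

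Let $\tau$ be one of the unmarked transpositions, and let $C$ be a marked cycle of some $\theta_i$ in the same orbit. We show how to \emph{absorb} $\tau$ into $C$. Let $\delta$ be the least length of a positive word in the permutations other than $\tau$ that carries a point of the support of $\tau$ into $C$. The moves $(\theta,\tau)\leftrightarrow(\tau,\tau\theta\tau)$, with marks carried along, bring $\tau$ to any position. They do not change $\delta$, because a shortest path meets the support of $\tau$ only at its start. If $\delta>0$ and $\theta$ is the first letter applied in a shortest word, the move $(\theta,\tau)\to(\theta\tau\theta^{-1},\theta)$ lowers $\delta$. So we can assume that $\delta=0$ and that $\tau$ follows $\theta_i$. Now replace $\theta_i,\tau$ by their product. Either $C$ is joined to another cycle, and we mark the union, or $C$ is cut in two, and we mark both halves. In the first case $\chi(Y)$ is unchanged and $|M|$ does not grow. In the second $\chi(Y)$ grows by $2$ and $|M|$ by $1$, and if the orbit breaks in two then each part contains a half of $C$. In both cases we get a seed of no larger cost.

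We first absorb all the unmarked transpositions. If a trade is now possible, we make it, mark a generic point of the component involved, and absorb the new transpositions into this mark and its descendants. The cost does not grow, and the number of marks in the special fibres drops. So the process stops.
\end{proof}

\section{The gluing theorem}\label{gluing}

\begin{thm}\label{glue}
Let $d=p+e$, with $p\geqslant5$ prime and $0\leqslant e<p$. If $\D$ has a seed of degree $e$ and cost at most $g$, then $\D$ is realizable.
\end{thm}

The empty seed, with Theorem~\ref{known}(a) for $d\leqslant 3$, gives back the three-point case of~\cite{SWZ}:

\begin{cor}\label{primedeg}
If $d$ is prime then $\D$ is realizable.
\end{cor}

We work over the field $\mathbb C_p$, which is abstractly isomorphic to $\mathbb C$. Its ring of integers is $\OO$, and a bar denotes reduction to $\overline{\mathbb F}_p$. We use two standard facts.
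\begin{itemize}
\item A cover of $\mathbb P^1$ of degree less than $p$, unbranched outside a set of points with distinct reductions, has good reduction~\cite[Exp.~XIII]{SGA}. Over the residue disc of each of these points it is thus a disjoint union of maps $u\mapsto u^k$ of the disc $|u|<1$.
\item A smooth proper analytic curve is projective, and its analytic maps to $\mathbb P^1$ are algebraic~\cite{Lut}. This applies to connected sums of projective curves, obtained by removing disjoint closed discs and identifying in pairs open annuli around them, with inner and outer ends exchanged.
\end{itemize}
The layout of the construction, a central piece with tails, is modelled on the stable reductions of~\cite{Wewers}.

\paragraph{Three lemmas}
The second lemma below is Henrio's~\cite{Henrio}. The third is a variant of the binomial normal form of Brezner and Temkin~\cite{BT}.

\begin{lemma}\label{residue}
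If $Q\in\overline{\mathbb F}_p[z]$ has degree $N\leqslant p+1$ and at least two distinct roots, then $dz/Q$ has a non-zero residue.
\end{lemma}

\begin{proof}
The poles have order at most $p$. If all residues vanish, integrating the partial fractions gives $1/Q=P'$, where $P(\infty)=0$ and $P$ has degree at most $N-2<p$. Then $P$ vanishes at $\infty$ to an order between $1$ and $N-2$. So $P'$ vanishes there to order less than $N$, which is absurd.
\end{proof}

\begin{lemma}\label{henrio}
Let $m_1,\ldots,m_r\in\mathbb F_p$, with $r\geqslant2$, have sum $0$ and no vanishing proper non-empty subsum. Then there are distinct $z_i\in\overline{\mathbb F}_p$ and $c\ne0$ such that
$\sum m_i/(z-z_i)=c/\prod(z-z_i)$.
\end{lemma}

\begin{proof}
The $r-1$ homogeneous equations $z_1=0$ and $\sum m_iz_i^k=0$, for $1\leqslant k\leqslant r-2$, have a non-zero solution. The $z_i$ are not all equal, so $\sum m_i/(z-z_i)\neq0$ by the assumption on subsums. This function vanishes to order at least $r$ at $\infty$. Hence it has $r$ distinct poles and no other zero.
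\end{proof}

Let $1\leqslant h\leqslant p+1$ with $h\ne p$, and let $\beta\in\OO^\times$. Set $\nu=1$ if $h<p-1$ and $\nu=2$ otherwise, so that $\nu(p-1)>h$. An analytic function has \emph{shape} $(h,\beta)$ if, on some annulus $1<|z|<R$, it equals
$$z^p+z^{p-h}(\beta+\eps(z))\qquad\text{with }|\eps(z)|\leqslant|z|^{-\nu}.$$
This holds for any series in $z^p\OO[[1/z]]$ with reduction $z^p+\bar\beta z^{p-h}+O(z^{p-h-\nu})$.

\begin{lemma}\label{annulus}
If $G_1$ and $G_2$ have the same shape, there are $1<R_1<R_2$ arbitrarily close to $1$ and an automorphism $\psi$ of the annulus $R_1<|z|<R_2$, preserving $|z|$, such that $G_1=G_2\circ\psi$.
\end{lemma}

\begin{proof}
Take radii close to $1$ with $R_2^h<R_1^{\nu(p-1)}$. It is enough to treat $G_2=z^p+\beta z^{p-h}$. For $\psi=z(1+u)$ the equation reads
$$(p-h)\beta u=\eps-z^h\big((1+u)^p-1\big)-\beta\big((1+u)^{p-h}-1-(p-h)u\big).$$
Consider the analytic functions $u$ on the closed annulus with sup norm at most $\delta=R_1^{-\nu}$. On this ball the right-hand side has Lipschitz constant at most $\max(|p|R_2^h,\delta^{p-1}R_2^h,\delta)<1$, and its norm at $u=0$ is at most $\delta$. As $(p-h)\beta$ is a unit, there is a solution. Since $\|u\|<1$, the map $\psi$ is an automorphism preserving $|z|$.
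\end{proof}

\begin{proof}[Proof of Theorem~\ref{glue}]
Take a reduced seed $Y\to S$ of cost $g_0\leqslant g$.

\case{Step 1: Numerical data.}
For each $j$, list the unused entries of $\pi_j$ and the negatives of the local degrees of the marks over $q_j$. The list has sum $p$; let $h_j+1$ be its length. No proper non-empty subsum is divisible by $p$. Indeed, such a subsum lies in $[-e,d]$, so it or its complement would be $0$, and a trade would be possible. Note that $h_j=0$ means that the list consists of one entry $p$.

Let $k_1,\ldots,k_s$ be the local degrees of the marks outside the special fibres. If over $q_j$ there are $u_j$ unmarked and $v_j$ marked points, then
$$h_j+1=\ell_j-u_j+v_j,\qquad \chi(Y)=\sum_j(u_j+v_j)-e-\sum_{i\leqslant s}(k_i-1).$$
With~\eqref{RH} this gives $\sum h_j+\sum_{i\leqslant s}(k_i+1)=p-1-2(g-g_0)$. Set $r=s+g-g_0$, and $k_i=1$ for $s<i\leqslant r$. Then
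\begin{equation}\label{budget}
h_1+h_2+h_3+\sum_{i=1}^r(k_i+1)=p-1.
\end{equation}

\case{Step 2: The central piece.}
Draw in $S$ a black and a white vertex joined by $r+1$ edges, and attach leaves to bring their valences to $p-h_1$ and $p-h_2$. By~\eqref{budget} this is possible, and the leaves can be distributed so that the regions have lengths $p+h_3,k_1,\ldots,k_r$. This dessin d'enfant gives a rational function $t=F(x)$ with $F(0)=0$, $F(1)=1$, poles of those orders at $\infty,\xi_1,\ldots,\xi_r$, and
$$F'=\kappa\,\omega,\qquad \omega=x^{p-1-h_1}(x-1)^{p-1-h_2}\prod_i(x-\xi_i)^{-k_i-1},$$
where $\kappa$ is a constant.

We claim that $0,1,\infty,\xi_1,\ldots,\xi_r$ have distinct reductions. Suppose that a residue disc contains several of them. Choose a coordinate $z$ vanishing at one of these, namely at $0$, $1$ or $\infty$ if the disc contains it, and scale it so that the others have coordinates $z_i$ with $\max|z_i|=1$. A constant multiple of $dF$ then reduces to $z^m\prod(z-\bar z_i)^{-k_i-1}dz$, and this form has no residues because $dF$ has none. If the origin is $0$, $1$ or $\infty$, multiply by $z^{\pm p}$ to turn $m$ into $-1-h_j$. The residues away from the origin still vanish, since the poles there have order less than $p$. Hence the residue at the origin vanishes too. In all cases we have contradicted Lemma~\ref{residue}, thanks to~\eqref{budget}.

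So the partial fraction expansion of $\omega$ has coefficients in $\OO$. Its polynomial part has degree $p-1+h_3\leqslant2p-2$. Therefore $\int_0^x\omega=\alpha x^p/p+\phi_0$, with $\alpha\in\OO$ and $\phi_0$ in the ring $A=\OO[x,(x-\xi_1)^{-1},\ldots,(x-\xi_r)^{-1}]$. If $\bar\alpha=0$ then $\bar\omega$ is a derivative, and so is $\bar\omega/(x^p(x-1)^p)$, against Lemma~\ref{residue}. Thus $\alpha$ is a unit, and $F(1)=1$ gives
$$F\in x^p+pA,\qquad \kappa\in p\,\OO^\times.$$

Let $(x_j,t_j)$ be the local coordinates $(x,t)$, $(x-1,t-1)$, $(1/x,1/t)$. Expanding $F$ we get
\begin{equation}\label{local1}
t_j\circ F=x_j^p\big(1+p\,x_j^{-h_j}U_j(x_j)\big)^{\pm1},\qquad U_j\in\OO[[x_j]],
\end{equation}
where $U_j(0)$ is a unit if $h_j>0$. Near $\xi_i$, with $v=x-\xi_i$, we get
\begin{equation}\label{local2}
F-c_i=v^p+p\,v^{-k_i}V_i(v),\qquad V_i\in\OO[[v]]^\times,
\end{equation}
where $c_i$ is the constant term of the Laurent series. Since $\bar c_i=\bar\xi_i^{\,p}$, the points $0,1,\infty,c_1,\ldots,c_r$ have distinct reductions. We realize the seed algebraically, with its marks outside the special fibres lying over $c_1,\ldots,c_s$.

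\case{Step 3: The rational tails.}
Fix $j$ with $h=h_j>0$. Apply Lemma~\ref{henrio} to the $j$-th list $m_1,\ldots,m_{h+1}$, and set $\bar G=\prod(z-\bar z_i)^{m_i}$, where the $\bar z_i$ are the resulting points. Then $\bar G'=cz^{p-h-1}+\ldots$ at infinity, so $\bar G=z^p+\bar\beta z^{p-h}+O(z^{p-h-1})$ for a unit $\beta$. If $h=p-1$, translate $z$ to remove the constant term. Lifting the $\bar z_i$ we get a function $G=\prod(z-z_i)^{m_i}$ of shape $(h,\beta)$. The numerator of $G'/G$ reduces to $c$, so for $R_2$ close to $1$ the function $G$ is unramified on $|z|<R_2$ away from the $z_i$.

Put $x_j=\lambda z$ in~\eqref{local1}, with $\lambda^h=\pm p\,U_j(0)/\beta$. Then $\lambda^{-p}\,t_j\circ F$ also has shape $(h,\beta)$, since its error term is bounded by $\max(|\lambda z|,|z|^{-h})$. Remove $|z|\leqslant R_1$ from the source of $F$ and $|z|\geqslant R_2$ from the source of $G$, and glue by Lemma~\ref{annulus}. The maps $F$ and $t_j=\lambda^pG$ agree on the overlap.

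\case{Step 4: The elliptic tails.}
Let $E$ be an elliptic curve over $\OO$ with supersingular reduction, and let $1/z$ be an odd formal parameter at its origin $o$. Frobenius kills $H^1(\bar E,\OO_{\bar E})$, so there is a function $\bar G$, regular away from $o$, with $\bar G-z^p$ regular at $o$. We can take it odd. The form $d\bar G$ is regular. It is non-zero, for otherwise $\bar G$ would be the $p$-th power of a function of degree $1$. So it vanishes nowhere, and $\bar G=z^p+\bar\beta z^{-1}+O(z^{-3})$ for a unit $\beta$. A lift $G$ with the same pole has shape $(p+1,\beta)$. For $R_2$ close to $1$ it is unramified outside the disc $|z|\geqslant R_2$ around $o$.

For $s<i\leqslant r$ put $v=\lambda z$ in~\eqref{local2}, with $\lambda^{p+1}=pV_i(0)/\beta$. Then $\lambda^{-p}(F-c_i)$ has shape $(p+1,\beta)$. As in Step 3 we glue in a copy of $E$, mapped by $c_i+\lambda^pG$.

\case{Step 5: The seed.}
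Each mark of $Y$, of local degree $k$ say, corresponds to a pole of order $k$. For a mark over $q_j$ this is a point $z_i$ of the $j$-th rational tail, and we let $H$ be the function $\lambda^pG$ of Step 3. For the mark over $c_i$ it is $\xi_i$, and we let $H=F-c_i$. Let $v$ be the coordinate $z-z_i$ or $x-\xi_i$. There is $\mu$ with $0<|\mu|<1$ such that, for $\rho<1$ close to $1$,
$$H=\mu v^{-k}(1+\eps(v)),\quad |\eps(v)|<1,\qquad\text{on }|\mu|<|v|^k<|\mu|/\rho.$$
As $k<p$, there is a root $u=H^{1/k}$. It identifies this annulus with the annulus $\rho<|u|^k<1$ around the mark, compatibly with the maps to $\mathbb P^1$. We remove $|v|^k\leqslant|\mu|$ and $|u|^k\leqslant\rho$, and glue.

\case{Conclusion.}
We have built a smooth projective curve with a map $f$ to $\mathbb P^1$. It is connected, because every component of $Y$ has a mark. Since $F\in x^p+pA$, and by~\eqref{local1} and~\eqref{local2}, what remains of the central piece has no point over $q_j$ if $h_j>0$, and just one, of local degree $p$, if $h_j=0$. What remains of a tail maps into the residue disc of the corresponding $q_j$ or $c_i$. So the local degrees of $f$ over $q_j$ are those of the unmarked points of $Y$ together with the unused entries, that is, they form $\pi_j$. All other ramification points of the pieces have been removed. By~\eqref{RH} the genus is $g$.
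\end{proof}

\section{Euclidean and spherical seeds}\label{models}

We call $a$ \emph{$e$-abundant} in a partition if it occurs there at least $\lfloor e/a\rfloor$ times. A triple $(a_1,a_2,a_3)$ is $e$-abundant if each $a_j$ is so in $\pi_j$. The triples $(3,3,3)$, $(2,4,4)$, $(2,3,6)$ are the \emph{Euclidean types}.

\paragraph{Handles}
The next device is akin to the composition of coset diagrams in~\cite{Conder}. Fix a Euclidean type and put $k=a_3-a_3/a_1$, so $k=2,2,3$ respectively. A \emph{handle} of a transitive triple with $\theta_1\theta_2\theta_3=1$ is a letter $x$ such that $\theta_3^k\theta_1(x)=x$ and the $\theta_3$-cycle of $x$ has length at least $k$.

\begin{lemma}\label{graft}
From a triple with a handle one gets another one, of the same genus, whose $j$-th partition has $a_3/a_j$ further entries $a_j$.
\end{lemma}

\begin{proof}
Add the letters $\mathbb Z/a_3$, on which $\theta_j$ acts by adding $a_3/a_j$. Let $x'=0$, $y'=\theta_1x'$ and $y=\theta_1x$. Replace $\theta_1$ by $(x\,x')\theta_1(x\,x')$ and $\theta_3$ by $\theta_3(y\,y')(x\,x')$. This preserves $\theta_3\theta_1$. In the cycles of $\theta_3$ it exchanges the strings $\theta_3y,\ldots,x$ and $\theta_3y',\ldots,x'$, both of length $k$, so the cycle types are preserved. The two modified cycles contain $x'$ and $\theta_2x'$ respectively, so the new triple is transitive. Finally, $x'$ is a handle, and the genus is given by~\eqref{RH}.
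\end{proof}

We encode a triple by a bracketed word. The permuted objects are the positions, $\theta_3$ rotates each bracket to the right, and $\theta_1$ sends each occurrence of a symbol to the next one, cyclically. The second partition is read from $\theta_3\theta_1$. Table~\ref{words} lists the triples we need. The position in lower case is a handle, and case is otherwise ignored.

\begin{table}[ht]\centering\small
\begin{tabular}{rllllc}
&word&$\theta_1$&$\theta_2$&$\theta_3$&genus\\\hline
1&\texttt{(aAA)}&$3$&$3$&$3$&1\\
2&\texttt{(AA)(Ab)}&$3,1$&$3,1$&$2,2$&0\\
3&\texttt{(aB)}&$1,1$&$2$&$2$&0\\
4&\texttt{(ABaBB)}&$3,2$&$3,2$&$5$&1\\
5&\texttt{(aAA)(AAA)}&$6$&$6$&$3^2$&2\\
6&\texttt{(aAB)(ABC)(BCC)}&$3^3$&$9$&$3^3$&2\\
7&\texttt{(aAB)(ABC)(BCD)(CDD)}&$3^4$&$6,6$&$3^4$&2\\\hline
8&\texttt{(ABaB)}&$2^2$&$4$&$4$&1\\
9&\texttt{(ABCbAC)}&$2^3$&$4,2$&$6$&1\\
10&\texttt{(aB)(B)}&$2,1$&$3$&$2,1$&0\\
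11&\texttt{(AZBCbAC)}&$2^3,1$&$4,3$&$7$&1\\
12&\texttt{(ABaBBB)}&$2,4$&$6$&$6$&2\\
13&\texttt{(ABaC)(BDECDE)}&$2^5$&$10$&$4,6$&2\\
14&\texttt{(BACaEDFD)(ECBGFG)}&$2^7$&$4^2,6$&$8,6$&2\\
15&\texttt{(ABCbDE)(FGEHFC)(DHIGAI)}&$2^9$&$4^3,6$&$6^3$&2\\\hline
16&\texttt{(ABCaBC)}&$2^3$&$3^2$&$6$&1\\
17&\texttt{(ABCDbACD)}&$2^4$&$3^2,2$&$8$&1\\
18&\texttt{(AZBCDbACD)}&$2^4,1$&$3^3$&$9$&1\\
19&\texttt{(AZZBCDbACD)}&$2^5$&$3^3,1$&$10$&1\\
20&\texttt{(zAB)(ABCC)}&$2^3,1$&$3^2,1$&$3,4$&0\\
21&\texttt{(zAB)(AB)}&$2^2,1$&$3,2$&$3,2$&0\\
22&\texttt{(AZEBCDbEACD)}&$2^5,1$&$3^3,2$&$11$&1\\
23&\texttt{(ABCDbAEF)(GZHEFHGCD)}&$2^8,1$&$3^5,2$&$8,9$&1\\
24&\texttt{(XBCYABZCAEFDGHd)(EYZXFIGHI)}&$2^{12}$&$3^8$&$15,9$&2\\\hline
\end{tabular}
\caption{Triples with a handle for the types $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$}\label{words}
\end{table}

\begin{prop}\label{euclid}
Let $(a_1,a_2,a_3)$ be $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$, with $e\geqslant2,6,14$ respectively, and suppose that it is $e$-abundant. Then $\D$ has a seed of degree $e$ and cost at most $3$. It has one of cost at most $2$ in each of these cases, where congruences are modulo $a_3$:
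\begin{itemize}
\item[(a)] $\gcd(e,a_3)>1$;
\item[(b)] $e\equiv1$ and some $\pi_j$ contains $1$ or $a_j+1$;
\item[(c)] $a_3=3$ and some $\pi_j$ contains $1$ or $2$;
\item[(d)] $a_3=3$, $e\equiv2$, $e\geqslant5$, and some $\pi_j$ contains $5$;
\item[(e)] $a_3=4$, $e\equiv3$, and $\pi_2$ or $\pi_3$ contains $2$, $3$ or $7$;
\item[(f)] $a_3=6$, $e\equiv1$, and $\pi_3$ contains $4$;
\item[(g)] $a_3=6$, $e\equiv5$, and either $\pi_2$ contains $2$, or $\pi_3$ contains one of $2,3,5,11$, or $\pi_3$ contains both $8$ and $9$.
\end{itemize}
\end{prop}

\begin{proof}
Raise a row of the table to degree $e$ by Lemma~\ref{graft}, and mark the points over $q_j$ whose local degree is not $a_j$. Rows 1, 8, 16 give cost $1$, and rows 9, 17, 18, 19 give cost $2$, whence (a). For $e\equiv1$ take the union of $(\pt{\un1},\pt{\un1},\pt{\un1})$ and of a torus from row 1, 8 or 16 with its mark over $q_j$. This has cost $3$, and a trade gives (b). Rows 2, 3, 4, 10, 11, 20, 21, 22 give cost $3$, and row 23 gives cost $4$. Up to permuting points $q_j$ with equal $a_j$, items (c) to (g) follow by one trade, or by two for row 23. The entry $5$ in (g) is $3+2$ in row 21.
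\end{proof}

\begin{prop}\label{spherical}
Let $(c,N)$ be $(3,12)$, $(4,24)$ or $(5,60)$, and suppose that $(2,3,c)$ is $e$-abundant. Then $\D$ has a seed of degree $e$ and cost at most $2$ if $e\geqslant6$ is even, if $e\equiv1,3\pmod N$, or if $c=5$ and $e\equiv5\pmod N$.
\end{prop}

\begin{proof}
The quotient map of $S$ by the triangle group $\Delta$ of type $(2,3,c)$ has degree $N$ and, with one mark, cost $0$. For odd $e$ we add copies of it to one of the genus-$0$ covers
$$(\pt{\un1},\pt{\un1},\pt{\un1}),\quad(\pt{2,\un1},\pt3,\pt{\un2,\un1}),\quad(\pt{2,2,\un1},\pt{3,\un1,\un1},\pt5).$$
Let $e$ be even. For $c=3$ raise row 16, 17 or 19 to degree $e$ and split each $6$ as $3+3$.

For $c=4,5$ let $C<\Delta$ be a rotation group of order $c$. Precomposing $S/C\to S/\Delta$ with $z\mapsto z^k$, branched at the two poles of $C$, we get a genus-$0$ cover $L_k=(\pt{2^*},\pt{3^*},\pt{c^*,\un k,\un k})$ of degree $kN/c$ and cost $1$. Let $L_0$ be empty. Write $e=kN/c+e_0$ with $0\leqslant e_0<N/c$. If $e_0=0$ take $L_k$, and if $e_0=6$ add to it the torus $(\pt{2^3},\pt{3^2},\pt{\un6})$. Otherwise we use the following genus-$0$ covers, of cost $2$ and degrees $2,4,8,10,14$:
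\begin{center}
\begin{tabular}{ll}
\texttt{(A)(A)}&$(\pt2,\pt{\un2},\pt{\un1,\un1})$\\
\texttt{(AAB)(B)}&$(\pt{2^2},\pt{3,\un1},\pt{\un3,\un1})$\\
\texttt{(ABACD)(B)(CD)}&$(\pt{2^4},\pt{3^2,\un2},\pt{5,\un1,\un2})$\\
\texttt{(AZZBC)(BAD)(CD)}&$(\pt{2^5},\pt{3^3,\un1},\pt{5,\un3,\un2})$\\
\texttt{(AZZBC)(BADE)(CEYYD)}&$(\pt{2^7},\pt{3^4,\un1,\un1},\pt{5,\un4,5})$.
\end{tabular}
\end{center}
Add the one of degree $e_0$ to $L_k$. For $k>0$ the cost is $3$, and we trade marks over $q_3$ whose degrees add up to a multiple of $c$. For $(c,e_0)=(4,4)$ and $(5,10)$ we use $3+1$ and $3+2$. In the other cases we use one of these sums:
\begin{align*}
(4,2)&:\ k,\ k+1,\ k+2,\ 2k+2;&(5,4)&:\ k,\ k+1,\ k+3,\ k+4,\ 2k+4;\\
(5,2)&:\ k,\ k+1,\ k+2,\ 2k+1;&(5,8)&:\ k,\ k+1,\ k+2,\ k+3,\ 2k+3.
\end{align*}
Every component keeps a mark. This fails only for $(c,e_0)=(5,2)$ and $k\equiv1\pmod5$. There we add the cover of degree $14$ to $L_{k-1}$, which is empty or has cost $0$ after a trade.
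\end{proof}

\section{Statement and exceptionality}\label{statement}

\begin{thm}\label{main}
The exceptional candidate branch data $(g\cdot T,S,d,n;\pi_1,\ldots,\pi_n)$ with $g\geqslant2$ are precisely:
\begin{enumerate}
\item[(1)] $(2\cdot T,S,2k,4;\pt{2^k},\pt{2^k},\pt{2^k},\pt{2^{k-4},3,5})$ with $k\geqslant4$;
\item[(2)] $(2\cdot T,S,16,4;\pt{2^8},\pt{2^8},\pt{2^8},\pt{1,3^5})$;
\item[(3)] $((n-3)\cdot T,S,4,n;\pt{2,2},\ldots,\pt{2,2},\pt{1,3})$ with $n\geqslant5$.
\end{enumerate}
\end{thm}

What we claim as new is the completeness of this list. We check here that its items are exceptional. For (3) this is Theorem~\ref{known}(b).

Item (1) reflects a theorem of Masur and Smillie~\cite{MS}. A realization would pull back the quadratic differential with simple poles at the four branching points to one with divisor $P+3Q$, where $P\ne Q$. In genus $2$ the divisor of a holomorphic quadratic differential is a sum of two fibres of the hyperelliptic map. These would be $P+Q$ and $2Q$, which is impossible.

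\begin{prop}
Item (2) is exceptional.
\end{prop}

\begin{proof}
The cycles of a product of two fixed-point-free involutions come in pairs of equal length. So $\theta_3$ and $\theta_4$ would define a possibly disconnected ribbon graph, with five $3$-valent vertices and a leaf, in which each region length occurs an even number of times.

A connected $3$-valent ribbon graph with two vertices has lengths $\pt{2,2,2}$, $\pt{1,1,4}$ or $\pt6$. One with four vertices either has two regions or is one of the six planar ones (see~\cite{Beau}), with lengths
$$\pt{3^4},\quad\pt{2,2,4,4},\quad\pt{1,1,5,5},\quad\pt{1,2,3,6},\quad\pt{1,1,2,8},\quad\pt{1^3,9}.$$
In a $3$-valent graph, a region adjacent to itself or to a region of length $1$ has length at least $4$.

The component $\Gamma$ of the leaf has one, three or five $3$-valent vertices. If it has one, its lengths are $\pt{1,3}$, and by the above lists the other components cannot complete the pairs. If it has three, its lengths must be $\pt{2,4,4}$, $\pt{3,3,4}$ or $\pt{2,2,6}$. If it has five, they must be $\pt{x,x,8-x,8-x}$, because Theorem~\ref{known}(d) excludes $\pt{8,8}$. In the last two cases $\Gamma$ arises by planting the leaf on an edge of a $3$-valent graph, which adds $3$ and $1$ to the lengths on the two sides. To get the required lengths, that edge would have to separate the two $1$'s of $\pt{1,1,4}$, or the $1$ and the $3$ of $\pt{1,2,3,6}$, or have the same region of $\pt{2,2,2}$ on both sides. There is no such edge.
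\end{proof}

\section{Realizability with three branching points}\label{three}

\begin{thm}\label{threethm}
Every candidate branch datum with $n=3$ and $g\geqslant2$ is realizable.
\end{thm}

\paragraph{Facts on primes}
Besides Bertrand's postulate we need the following.

\begin{prop}\label{primes}
\begin{itemize}
\item[(P1)] Let $p$ be the largest prime not exceeding $d$, and $e=d-p$. Then $p\geqslant23,89,113,523$ if $e\geqslant4,6,8,14$ respectively, and $p\geqslant40e$ if $e\geqslant18$.
\item[(P2)] If $d$ is even and $16\leqslant d\leqslant4\cdot10^{18}$, there is a prime $e$ with $d-e$ prime, and the least one satisfies $e+1<d/2$.
\item[(P3)] If $d>4\cdot10^{18}$, every invertible class modulo $24$ or $60$ contains a prime $p$ with $17\leqslant d-p\leqslant d/205$.
\item[(P4)] Let $(c,d_0,e_0)$ be $(3,36,5)$, $(4,50,7)$ or $(6,114,17)$. If $d\geqslant d_0$, both classes $\pm1$ modulo $c$ contain a prime $p\geqslant2c(c+1)$ with $d/2<p\leqslant d-e_0$.
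\end{itemize}
\end{prop}

\begin{proof}
By~\cite{BMOR} we have $|\vartheta(x;q,a)-x/\varphi(q)|<x/(160\log x)$ for $3\leqslant q\leqslant10^5$, $\gcd(a,q)=1$ and $x\geqslant8\cdot10^9$. Since $\varphi(q)\leqslant16$ and $\log x>42$ in our range, this gives (P3), hence (P1) for $d>4\cdot10^{18}$. The rest of (P1), and (P2), are read from the record prime gaps and record minimal Goldbach partitions in~\cite{OHP}. By~\cite{Molsen}, for $m\geqslant118$ every invertible class modulo $12$ contains a prime between $m$ and $4m/3$. This gives (P4) for $d\geqslant175$. For smaller $d$ use the primes $29$, $31$, $41$, $43$, $53$, $73$, $79$, $89$, $97$, $101$, $137$, $151$.
\end{proof}

\paragraph{A minimal counterexample}
In the rest of the section $\D$ is a counterexample to Theorem~\ref{threethm} of least degree $d$. Proposition~\ref{morepoints}, whose proof does not use this section, shows that Theorem~\ref{main} holds in all degrees below $d$. By Theorem~\ref{known} all $\ell_j\geqslant3$, so $d\geqslant11$.

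Call $e$ \emph{admissible} if $p=d-e$ is prime and $0\leqslant e<p$. By Theorem~\ref{glue}, \emph{no seed of admissible degree has cost at most $g$}. The empty seed and $(\pt{\un1},\pt{\un1},\pt{\un1})$ show that $d$ and $d-1$ are composite, so $d\geqslant15$. The torus $(\pt3,\pt{\un3},\pt{\un3})$ shows that
\begin{equation}\label{no3}
\text{if $d-3$ is prime then no $\pi_j$ contains $3$.}
\end{equation}

\begin{lemma}\label{weak}
Let $\rho_1,\rho_2,\rho_3$ be partitions of $e<d$ of total length at least $e+2-2\gamma$, with $\gamma\geqslant0$. Suppose that $e$ is prime, or that some $\rho_j$ is $\pt e$, or that $\gamma\geqslant2$. Then they are the special fibres of a connected cover of genus at most $\gamma$.
\end{lemma}

\begin{proof}
Since points can be split, we may add entries together until the total length is $e+2-2\gamma$ or all $\rho_j$ are $\pt e$. In the first case use Corollary~\ref{primedeg}, Theorem~\ref{known}(a) or the minimality of $d$; if a partition is trivial, the cover is $z^e$. Otherwise $2\gamma\geqslant e$. For odd $e$ use Theorem~\ref{known}(a), and for even $e$ realize $(\pt e,\pt e,\pt{1,e-1})$ and join.
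\end{proof}

Given an admissible $e$, sort $\pi_j$ increasingly. Let $k_j$ be the least number of initial entries whose sum $s_j$ is at least $e$, and let $m_j$ be the last of them. The \emph{truncation} $\rho_j$ is the partition of $e$ formed by these entries, with the last one lowered and marked if $s_j>e$. Put $K=k_1+k_2+k_3$. Comparing averages gives $k_j\geqslant s_j\ell_j/d$, so $K\geqslant e-(2g-2)e/d$. As $e<d/2$, we get
\begin{equation}\label{lower}
K\geqslant e+2-g.
\end{equation}
If $g\geqslant4$, Lemma~\ref{weak} with $\gamma=g-2$ now gives a seed of cost at most $g$. Therefore $g\in\{2,3\}$.

The entries of $\pi_j$ after the first $k_j$ have sum at most $p$. So, for any positive $w=(w_1,w_2,w_3)$, relation~\eqref{RH} gives
\begin{equation}\label{upper}
p\Big(1-\sum_j\frac1{w_j}\Big)\leqslant K-e+2g-2+\sum_j\sum_x\Big(1-\frac x{w_j}\Big),
\end{equation}
where $x$ runs over those of these entries that are less than $w_j$.

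We call $\D$ \emph{flat} of a Euclidean type $(a_1,a_2,a_3)$ if $g=2$ and, up to reordering, all entries of $\pi_j$ are at least $a_j$ for each $j$. We will show that $\D$ is flat, and then that it cannot be.

\paragraph{Odd degree}

\begin{prop}\label{odd}
If $d$ is odd then $\D$ is flat of type $(3,3,3)$.
\end{prop}

\begin{proof}
Let $e$ be the least admissible number. It is even and positive.

\case{Case 1:} \emph{Some $m_j$, say $m_1$, is at most $2$.}
Omitting an entry $1$ if $s_1=e+1$, we find a sub-array $\rho$ of $\pi_1$ with sum $e$, made of $1$'s and $2$'s, of length $k\geqslant\max(e/2,k_1-1)$. By~\eqref{lower} and Lemma~\ref{weak} there is a seed $(\rho,\rho_2,\rho_3)$ of genus at most $2$. So $g=2$ and $s_2,s_3>e$. Applying the lemma with $\gamma=1$ to $\rho$, $\rho_j$ and $\pt{\un e}$, we see that $k+k_j\leqslant e-2$ for $j=2,3$. Hence
$$k_2,k_3\leqslant e/2-2,\qquad K-e+2\leqslant e/2-1,\qquad e\geqslant6,\qquad m_1=2,\qquad m_2,m_3\geqslant3.$$
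Since $\rho$ is obtained from $\pt{2^*}$ by splitting, we can use Propositions~\ref{euclid}(a) and~\ref{spherical} as if $2$ were $e$-abundant in $\pi_1$. In particular $4$ fails to be $e$-abundant in one of $\pi_2,\pi_3$, say in $\pi_3$.

If $e\leqslant12$ then $k_j\leqslant e/3$ and $s_j>e$ give $m_j\geqslant4$ for $j=2,3$. Then~\eqref{upper} with $w=(2,4,5)$ gives $p\leqslant11e-24$, against (P1). So $e\geqslant14$. If $3$ is $e$-abundant in neither $\pi_2$ nor $\pi_3$, the same $w$ gives
$$\frac p{20}\leqslant\frac e2+\frac e3\Big(\frac14+\frac25\Big)+\frac e{20},$$
so $p<16e$, against (P1). Thus, reordering if necessary, $3$ is $e$-abundant in $\pi_2$. Then none of $3,4,5,6$ is so in $\pi_3$, and $w=(2,3,7)$ gives
$$\frac p{42}\leqslant\frac e2-1+\sum_{x=3}^6\Big(\frac ex-1\Big)\Big(1-\frac x7\Big).$$
This reads $p\leqslant36.9\,e-102$, again against (P1).

\case{Case 2:} \emph{All $m_j$ are at least $3$.}
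Apply Lemma~\ref{weak} with $\gamma=g-2$ to $\rho_i$, $\rho_j$ and $\pt{\un e}$. We see that $k_i+k_j\leqslant e-2\gamma$ for $i\ne j$, whence $K-e+2g-2\leqslant e/2+2$.

Suppose that $3$ is not $e$-abundant in some partition, say $\pi_3$. Then $e\geqslant4$, and~\eqref{upper} with $w=(3,3,4)$ gives $p\leqslant7e+21$. By (P1) we have $e=4$ and $p\geqslant23$, and $\pi_3$ contains no $3$. If it contains $4$, then $k_1=k_2=1$, for otherwise $(\rho_1,\rho_2,\pt4)$ gives a seed of cost at most $2$. Then $w=(4,4,4)$ gives $p\leqslant16$, which is false. So $m_3\geqslant5$, and counting as for~\eqref{upper} gives $p\leqslant4+2\lfloor p/3\rfloor+\lfloor p/5\rfloor$. This is false for all primes $p\geqslant23$.

So $(3,3,3)$ is $e$-abundant. By Proposition~\ref{euclid} we have $g=2$, and no entry is $1$ or $2$.
\end{proof}

\paragraph{Even degree}

\begin{prop}\label{even}
If $d$ is even then $\D$ is flat.
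\end{prop}

\begin{proof}
We distinguish two ranges.

\case{Case 1:} $d\leqslant4\cdot10^{18}$.
Let $e$ be the least prime of (P2), so Lemma~\ref{weak} holds for all $\gamma$. If some $s_j=e$, then~\eqref{lower} and $\gamma=g-1$ give cost at most $g$. So all $s_j\geqslant e+1$, and
$$K\geqslant(e+1)\big(1-(2g-2)/d\big)>e+2-g.$$
Now $\gamma=g-2$ gives cost at most $g$ unless $g=2$ and $K=e+1$. Since $k_j\geqslant s_j/m_j$, we deduce that $\sum1/m_j\leqslant1$. If equality holds, the first $k_j$ entries of $\pi_j$ all equal $m_j$, and $\D$ is flat. Otherwise $\sum1/m_j\leqslant41/42$, while~\eqref{RH} gives
\begin{equation}\label{floors}
p-3\leqslant\sum_j\lfloor(p-1)/m_j\rfloor.
\end{equation}
So $p\leqslant83$. As $d-1$ is composite, inspection of these degrees leaves $e=3$ with $p\geqslant13$, and $e=5$ with $p\geqslant23$.

If $e=3$, the $k_j$ are $2,1,1$, and $m_2,m_3\geqslant4$. By~\eqref{no3} and~\eqref{floors} we have $m_1=2$. Since $s_1\geqslant4$, the datum is flat of type $(2,4,4)$.

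If $e=5$, the $k_j$ are $2,2,2$, or $4,1,1$, or $3,2,1$, and $m_j\geqslant6/k_j$. By~\eqref{floors} the $m_j$ cannot dominate $(3,3,4)$ or $(2,4,6)$ in any order. This leaves $k_j=3,2,1$ with $m_1=2$ and $m_2=3$. Since all $s_j\geqslant6$, the datum is flat of type $(2,3,6)$.

\case{Case 2:} $d>4\cdot10^{18}$.
Let $w_j$ be the least $x\leqslant6$ such that the entries of $\pi_j$ equal to $x$ have sum at least $d/205$, with $w_j=7$ if there is none. Since $\sum_{x<7}(1/x-1/7)<1.6$, we have $\ell_j\leqslant d/w_j+1.6\,d/205$. But $\sum\ell_j\geqslant d-4$ and $4.8/205+4/d<1/42$, so $\sum1/w_j>41/42$, whence $\sum1/w_j\geqslant1$. Order the $w_j$ increasingly, and choose $e$ by (P3). Every $w_j\leqslant6$ is then $e$-abundant.

If $w_1=1$, or $w_1=w_2=2$, we have the genus-$0$ seed $(\pt{1^*},\pt{\un e},\pt{\un e})$, or $(\pt{2^*,\un1},\pt{2^*,\un1},\pt{\un e})$. If $w=(2,3,c)$ with $c\leqslant5$, Proposition~\ref{spherical} applies for a suitable $e$. Indeed one of $d-1,d-3$ is prime to $6$, and one of $d-1,d-3,d-5$ is prime to $30$.

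So $w$ is Euclidean, and $g=2$ by Proposition~\ref{euclid}. If $3\mid w_3$ and $3\nmid d$, we can take $3\mid e$ and use item (a). Otherwise both classes $e\equiv\pm1\pmod{w_3}$ are available. Items (b) to (g) then show that no $\pi_j$ has an entry less than $w_j$.
\end{proof}

\paragraph{Flat data}
Let $\D$ be flat of type $(a_1,a_2,a_3)$. The \emph{excess} of $\pi_j$ is
$$\eps_j=\frac d{a_j}-\ell_j=\sum_{x\in\pi_j}\Big(\frac x{a_j}-1\Big)\geqslant0,$$
and~\eqref{RH} reads $\eps_1+\eps_2+\eps_3=2$. The entries of $\pi_j$ greater than $a_j$, that we call \emph{large}, have sum at most $a_j(a_j+1)\eps_j$. So $a_j$ is $e$-abundant as soon as $p\geqslant a_j(a_j+1)\eps_j$. In particular Proposition~\ref{euclid} applies with the primes of (P4).

We also use the following well-known operation, that we call \emph{dividing by $m$}. Suppose that all entries of two partitions are multiples of $m$, and that the third can be cut into $m$ partitions of $d/m$. Dividing the former by $m$, cutting the latter and discarding trivial partitions, we get a candidate branch datum of genus $2$ and degree $d/m$. A realization of it, followed by $z\mapsto z^m$, realizes $\D$. So the new datum must be listed in Theorem~\ref{main}.

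\begin{proof}[End of the proof of Theorem~\ref{threethm}]
By Propositions~\ref{odd} and~\ref{even} there are three cases to exclude. The small seeds written below have cost at most $2$. Unless another reason is given, they exist by Lemma~\ref{weak} or Theorem~\ref{known}.

\case{Case 1:} \emph{Type $(3,3,3)$.}
Let $d\geqslant36$. If $3\nmid d$, use Proposition~\ref{euclid}(a). Suppose that $3\mid d$. A partition with an entry prime to $3$ has two of them, and the smaller is $4$ or $5$, so (b) or (d) applies. Otherwise the large entries are one $9$ or two $6$'s, and $\D$ is realized by Lemma~\ref{graft} from row 5, 6 or 7.

Let $d<36$. A partition without $3$'s has excess at least $d/12>1$, so at least two partitions contain $3$. By~\eqref{no3}, $d$ is one of $15,21,25,27,28,33,35$. For $d=25,28$ each $\eps_j$ is at least $1/3$, hence at most $4/3$, and (a) applies with $p=19$. In the other degrees $e=4$ is admissible. If some partition contains $4$, use $(\pt4,\pt{3,\un1},\pt{\un4})$ in a suitable order. If all contain $3$, use $(\pt{3,\un1},\pt{3,\un1},\pt{3,\un1})$. Otherwise some excess is at least $2d/15$, so the partitions are $\pt{3^5},\pt{3^5},\pt{5^3}$, and we divide by $3$.

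\case{Case 2:} \emph{Type $(2,4,4)$, with $d$ even.}
Let $d\geqslant50$. A partition with an odd entry has two. The smaller is a $3$ in $\pi_1$, or a $5$ or $7$ in $\pi_2$ or $\pi_3$, so Proposition~\ref{euclid}(b) or (e) applies. Hence all entries are even. If $d\equiv2\pmod4$ then, up to order, the excesses are $(1,\frac12,\frac12)$ or $(0,\frac12,\frac32)$, and $\D$ comes from one of the rows 12 to 15. If $4\mid d$, we divide by $2$, cutting $\pi_1$. The new datum is exceptional only if, up to order, the partitions of $\D$ are $\pt{2^*},\pt{4^*},\pt{4^*,6,10}$. In this case we cut the last one instead, keeping $6$ and $10$ together if $8\mid d$ and apart otherwise. The new datum then has three branching points.

Let $d<50$, so $d$ is one of $16,22,26,28,34,36,40,46$. Each of $\pi_2,\pi_3$ contains $4$ or $5$, for otherwise its length would be at most $2$ or its excess at least $d/4-\lfloor d/6\rfloor>2$. If $d\neq26,40$ then $e=5$ is admissible, and we use $(\pt{2,2,\un1},\pt5,\pt{\un5})$ or $(\pt{2,2,\un1},\pt{4,\un1},\pt{4,\un1})$.

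For $d=26,40$ take $e=9$. If $\pi_2$, say, contains $4$ and $5$, use $(\pt{2^4,\un1},\pt{4,5},\pt{x,\un{9-x}})$ with $x\in\{4,5\}$. If both $\pi_2$ and $\pi_3$ contain $4$ twice, use $(\pt{2^4,\un1},\pt{4,4,\un1},\pt{4,4,\un1})$. This cover is induced by multiplication by $3$ on the quotient of $\mathbb C/\mathbb Z[i]$ by the rotation of order $4$. Since $\ell_2,\ell_3\geqslant d/4-2$, the only triples left are
$$(\pt{2^{20}},\pt{4^{10}},\pt{5^8})\qquad\text{and}\qquad(\pt{2^{13}},\pt{4^5,6},\pt{5^4,6}).$$
The first can be divided by $2$. For the second, realize $(\pt{2^5,\un1,\un1,\un1},\pt{4,4,\un2,\un3},\pt{5,5,\un3})$ in genus $0$ by Corollary~\ref{primedeg}, and precompose with the double cover branched at the six underlined points.

\case{Case 3:} \emph{Type $(2,3,6)$, with $d$ even.}
Let $d\geqslant114$. By Proposition~\ref{euclid}(a) we have $6\mid d$. By (b) and (g) we have $3\notin\pi_1$, $4\notin\pi_2$ and $7,11\notin\pi_3$, and $\pi_3$ does not contain both $8$ and $9$. Then all entries of $\pi_1$ are even.

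If those of $\pi_3$ are also even, we divide by $2$, putting all large entries of $\pi_2$ in the same half. The new datum contains $\pt{3^*}$, so it is not exceptional. Otherwise $\pi_3$ has two odd entries, and the smaller is $9$. Then $8\notin\pi_3$, and $1\leqslant\eps_3\leqslant2$ forces all entries of $\pi_3$ and of $\pi_2$ to be multiples of $3$. We divide by $3$, cutting $\pi_1$. The new datum is exceptional only if the partitions of $\D$ are $\pt{2^*},\pt{3^*},\pt{6^*,9,15}$, and these come from row 24.

Let $d<114$. Since $\ell_3\geqslant3$ we have $d\geqslant18$, hence $d=22$ or $d\geqslant26$. Then $d/3-\lfloor d/4\rfloor>2$, so $\pi_2$ contains $3$. By~\eqref{no3}, one of the following holds.
\begin{itemize}
\item $d\in\{28,52,88\}$. Use $(\pt{2^4,\un1},\pt{3^3},\pt{\un9})$. For $d=28$ there are enough $3$'s because $\eps_3\geqslant2/3$.
\item $d\in\{58,94\}$. Use $(\pt{2^7,\un1},\pt{3^5},\pt{x,\un{15-x}})$, where $x\leqslant10$ is the least entry of $\pi_3$.
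\item $d\in\{36,66,78,96\}$. If $\pi_3$ contains $6$ or $7$, use $\pt{2^3,\un1}$ and $\pt{3,3,\un1}$ with $\pt{6,\un1}$ or $\pt7$. Otherwise the integer $\eps_3$ is at least $d/24$, so $d=36$, $\eps_3=2$ and $\ell_3=4$. If $\pi_3$ contains $8$ and $9$, row 23 gives a seed of cost $2$ and admissible degree $17$. If not, either its entries are even or it is $\pt{9^4}$, and we divide as above.\qedhere
\end{itemize}
\end{proof}

\section{Realizability with more branching points}\label{more}

Put $v_j=d-\ell_j$. We recall two reduction moves from~\cite[Section~2]{BP}, based on~\cite{EKS}. For $d\geqslant3$, each replaces $\pi_1,\pi_2$ by a single partition $\pi$, and gives a candidate branch datum whose realizability implies that of the original one.
\begin{itemize}
\item Move $A_1$ applies if $v_1+v_2\leqslant d-1$, and it preserves the genus.
\item Move $A_2$ applies if $v_1+v_2\geqslant d-1$ and $v_3+\ldots+v_n\geqslant d-1$. Here $\pi=\pt{d/2,d/2}$ if $\pi_1=\pi_2=\pt{2^*}$, and $\pi$ is $\pt d$ or $\pt{1,d-1}$ otherwise.
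\end{itemize}
We also use the fact, proved in~\cite{Pako}, that a datum with $g=0$, $n\geqslant4$ and a length-$2$ partition is realizable. With Theorem~\ref{threethm}, the next statement completes the proof of Theorem~\ref{main}.

\begin{prop}\label{morepoints}
If Theorem~\ref{threethm} holds in degree $d$, then so does Theorem~\ref{main}.
\end{prop}

\begin{proof}
By Theorem~\ref{known}(a,b) we can assume $d\geqslant3$ and $d\ne4$. Let $\D$ be exceptional with $g\geqslant2$, so $n\geqslant4$. We argue by induction on $n$.

\case{Case 1:} $n=4$.
Move $A_1$ would give a realizable datum, so $v_i+v_j\geqslant d$ for all $i\ne j$, and $A_2$ applies to every pair. If at most two partitions are $\pt{2^*}$, reorder so that $\pi_1$ and $\pi_3$ are not. Then $A_2$ gives a datum that is realizable by Theorem~\ref{known}(a,c). So we can assume $\pi_1=\pi_2=\pi_3=\pt{2^k}$. Now $A_2$ gives
$$((g-1)\cdot T,S,2k,3;\pt{k,k},\pt{2^k},\pi_4),$$
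which must be exceptional. By Theorem~\ref{known}(d), $\D$ is item (1) or (2).

\case{Case 2:} $n\geqslant5$.
Move $A_2$ applies to no pair. Indeed it would give a datum with at least four partitions, one of them $\pt d$, $\pt{1,d-1}$ or $\pt{d/2,d/2}$, and such a datum is realizable by Theorem~\ref{known} and the fact just recalled. Hence $A_1$ applies to some pair, and by induction the result is item (1) or (2). Then two partitions of $\D$ are $\pt{2^*}$. Their $v_j$ have sum $d$ and the other $v_j$ have sum $d+2$, so $A_2$ applies to them, a contradiction.
\end{proof}

\end{document}
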